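\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UW}{\textnormal{UW}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}
\title[Urysohn width and quantitative rectifiability]{A note on Urysohn width, Hausdorff measure, and quantitative rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This note gives a quantitative form of a theorem of David and Le Donne \cite{DL}: a compact metric space of topological dimension $n$ and finite $\HH^n$-measure has an $n$-rectifiable subset of positive measure. We show that such a space contains a bi-Lipschitz copy of most of a cube. The size and distortion of the copy are controlled by $\HH^n(X)$ and the Urysohn width $\UW_{n-1}(X)$, which is positive exactly when $X$ has dimension at least $n$.

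\begin{thm}\label{mainthm}
For each $n\geq 1$ there is a constant $C_n$ with the following property. Let $X$ be a compact metric space with topological dimension $n$ and $\HH^n(X)<\infty$. Put $w=\UW_{n-1}(X)$, and let $M\geq 3$ satisfy $\HH^n(X)\leq Mw^n$. Let $0<\epsilon<1$ and
$$ L = C_n\,\epsilon^{-2} M(\log M)^{n+2}. $$

Then there are a compact set $E\subseteq[0,w]^n$ with $|E|\geq(1-\epsilon)w^n$ and a map $\sigma\colon E\to X$ such that
\begin{equation}\label{bilip}
L^{-1}|y-z|\leq d(\sigma(y),\sigma(z))\leq |y-z| \quad\text{for all } y,z\in E.
\end{equation}
\end{thm}

The proof in \cite{DL} rests on a theorem of Bate \cite{Bate}, and it needs either positive lower density almost everywhere or results announced by Cs\"ornyei and Jones. Bate and Weigt \cite[Theorem 1.3]{BW} have since made the statement unconditional. These arguments give no bound on the size or the distortion of the rectifiable piece. Theorem~\ref{mainthm} supplies both under the hypotheses of Bate and Weigt, and its proof is independent of \cite{Bate, BW}.

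If the dimension of $X$ is witnessed by a given Lipschitz map, we can invert that map. Recall that a continuous map $f\colon X\to[0,1]^n$ is \textit{essential} if no continuous map $X\to\partial[0,1]^n$ agrees with $f$ on $f^{-1}(\partial[0,1]^n)$.

\begin{thm}\label{sectionthm}
Let $X$ be a compact metric space with $\HH^n(X)<\infty$, let $f\colon X\to[0,1]^n$ be essential and $1$-Lipschitz, and let $0<\epsilon<1$.

Then there are a compact set $E\subseteq[0,1]^n$ with $|E|\geq 1-\epsilon$ and a map $\sigma\colon E\to X$ with $f\circ\sigma=\mathrm{id}_E$ whose Lipschitz constant is at most $C_n\epsilon^{-2}\HH^n(X)$.
\end{thm}

Our conventions are as follows. We write $|E|$ for Lebesgue measure and normalize $\HH^n$ to agree with it on $\RR^n$. The \textit{Urysohn width} $\UW_{n-1}(X)$ is the infimum of those $s$ for which $X$ has a continuous map, with fibers of diameter at most $s$, to a simplicial complex of dimension at most $n-1$. Its relation to dimension, stated above, is due to Alexandroff. By Szpilrajn's theorem, $\HH^n(X)<\infty$ forces the topological dimension to be at most $n$. Both facts can be found in \cite{HW}.

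Quantitative results of this kind were known in more restricted settings. For subsets of $\RR^N$ with bounded measure and nondegenerate topology, they are due to Jones, Katz and Vargas \cite{JKV} in codimension one and to David and Semmes \cite{DS00} in all codimensions; see also \cite{Villa}. The constants there depend on $N$, although one obtains Lipschitz graphs, which we do not. For abstract spaces, G.~C.~David \cite{GCD16} proved that compact, oriented, Ahlfors $n$-regular, linearly locally contractible $n$-manifolds are uniformly rectifiable. Theorems~\ref{mainthm} and~\ref{sectionthm} assume no Euclidean embedding, doubling property, density bound or local topological condition. Theorem~\ref{mainthm} also complements the inequalities of Guth \cite{Guth} and of Liokumovich, Lishak, Nabutovsky and Rotman \cite{LLNR}, according to which large width forces large measure.

The uniformity of the bounds has two consequences. In the first, $\HH^n(X)$ is allowed to be infinite.

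\begin{cor}\label{cor}
\leavevmode
\begin{enumerate}[(i)]
\item Let the compact space $X$ be a Gromov--Hausdorff limit of compact spaces $X_k$ with $\inf_k\UW_{n-1}(X_k)>0$ and $\sup_k\HH^n(X_k)<\infty$. Then $X$ contains a bi-Lipschitz copy of a subset of $\RR^n$ of positive measure.
\item Let $X$ be complete and Ahlfors $n$-regular. If there is $c>0$ such that $\UW_{n-1}(\overline B(x,r))\geq cr$ for all $x\in X$ and $0<r<\diam X$, then $X$ is uniformly rectifiable in the sense of \cite{GCD16}.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), apply Theorem~\ref{mainthm} to each $X_k$ with the same $M$ and with $\epsilon=1/2$. Realize the convergence in a compact space, and pass to a Hausdorff limit of the graphs of the maps $\sigma_k\colon E_k\to X_k$. The limit is the graph of a map satisfying \eqref{bilip}, and its domain has measure at least $\inf_k|E_k|>0$. For (ii), apply Theorem~\ref{mainthm} to closed balls.
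\end{proof}

The linear dependence on $\HH^n(X)$ in Theorem~\ref{sectionthm} is optimal: take $X=[0,M]\times[0,1]^{n-1}$ and let $f$ divide the first coordinate by $M$. In Theorem~\ref{mainthm}, some dependence on $M$ is necessary. Otherwise the preceding argument, applied to the metrics $\min\{k|y-z|,|y-z|^{1/2}\}$ on $[0,1]^n$, would find a rectifiable set of positive measure in a snowflaked cube. We do not claim that the rate in Theorem~\ref{mainthm}, or the power of $\epsilon$ in either theorem, is optimal.

\section{Proof of Theorem \ref{sectionthm}}\label{sec2}

The letters $C$ and $c$, with or without numerical subscripts, denote positive constants depending only on $n$. Balls are open. Throughout this section, $X$ is a compact metric space with $\HH^n(X)<\infty$. We use Eilenberg's inequality \cite[2.10.25--26]{Federer} in two ways. First, almost every fiber of a Lipschitz map $X\to\RR^n$ is finite. Second, if $\phi\colon X\to\RR$ is $1$-Lipschitz and $\kappa\geq0$ is Borel, then
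\begin{equation}\label{eilenberg}
\int_\RR\int_{\{\phi=t\}}\kappa\,d\HH^{n-1}\,dt\leq C\int_X\kappa\,d\HH^n.
\end{equation}

The following lemma is the uncrossing argument from combinatorial optimization; compare \cite{ST}.

\begin{lemma}\label{uncross}
Let $\omega$ be a Borel measure on $X$, and let $\{B_i\}$ be a finite open cover of $X$ with $\omega(\partial B_i)<\infty$. Then there are disjoint open sets $B_i'\subseteq B_i$ that cover $X\setminus\bigcup_j\partial B_j$ and satisfy $\omega(\partial B_i')\leq\omega(\partial B_i)$ for every $i$.
\end{lemma}
\begin{proof}
For open sets $U,W$ we have $\partial(U\setminus\overline W)\subseteq(\partial U\setminus W)\cup(\partial W\cap U)$. Therefore
$$ \omega(\partial(U\setminus\overline W))+\omega(\partial(W\setminus\overline U))\leq\omega(\partial U)+\omega(\partial W). $$
So we can remove from one of the two sets the closure of the other, without increasing the measure of its boundary. Do this once for each pair of indices. The sets only shrink, their boundaries stay in $\bigcup_j\partial B_j$, and points outside this union stay covered.
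\end{proof}

Now fix a $1$-Lipschitz map $f\colon X\to\RR^n$ and an open set $\Omega\subseteq X$. In place of the stable values used in \cite{DL}, we use a degree with values in the compactly supported \v{C}ech cohomology group $H^n_c(\Omega)$, with integer coefficients. Degrees of this type come from the theory of Lebesgue area; see \cite{Federer52}.

\begin{definition}
Let $U\subseteq\Omega$ be open and $y\in\RR^n\setminus f(\partial U)$. If $D$ is a ball containing $y$ and missing $f(\partial U)$, then $f\colon U\cap f^{-1}(D)\to D$ is proper. We define $\deg(U,y)$ to be the image of the orientation class under
$$ H^n_c(D)\longrightarrow H^n_c(U\cap f^{-1}(D))\longrightarrow H^n_c(\Omega), $$
where the first map is $f^*$ and the second is extension by zero. By naturality, this does not depend on $D$.
\end{definition}

\begin{lemma}\label{degree}
The degree has the following properties.
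\begin{enumerate}[(i)]
\item $\deg(U,\cdot)$ is locally constant, and it vanishes outside $f(U)$.
\item If $U_1,\dots,U_k$ are disjoint open subsets of $U$ that cover $\overline U\cap f^{-1}(y)$, then $\deg(U,y)=\sum_i\deg(U_i,y)$, all terms being defined.
\item If $\deg(\Omega,y)=0$, then $(f-y)/|f-y|\colon\partial\Omega\to S^{n-1}$ extends to a continuous map $\overline\Omega\to S^{n-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the definition. In (ii), the fiber misses $\partial U$ and every $\partial U_i$. By compactness, $U\cap f^{-1}(D)$ is the disjoint union of the sets $U_i\cap f^{-1}(D)$ when $D$ is small, which gives the formula.

For (iii), identify $H^n_c(\Omega)$ with $\check H^n(\overline\Omega,\partial\Omega)$. Up to sign, $\deg(\Omega,y)$ is the coboundary of the pullback to $\partial\Omega$ of a generator of $\widetilde H^{n-1}(S^{n-1})$. Since $\overline\Omega$ has dimension at most $n$, Hopf's extension theorem \cite[Chapter VIII]{HW} says that the map extends if this class vanishes.
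\end{proof}

A \textit{box of size $\ell$} is a product of $n$ open intervals with lengths in $[\ell,3\ell]$. Cubes are open and parallel to the axes, and $\ell(Q)$ is the side length of $Q$. For an open set $U$ and a Borel set $R\subseteq\RR^n$, put
$$ V(U,R)=\HH^n(U\cap f^{-1}(R)),\qquad P(U,R)=\HH^{n-1}(\partial U\cap f^{-1}(R)). $$
Let $R$ be a box of size $\ell$ with $P(U,R)<\infty$, so that $f(\partial U)\cap R$ is null. For $y\in R\setminus f(\partial U)$, consider the shadow
$$ Z(U,R,y)=\{z\in R: [y,z]\cap f(\partial U)\neq\emptyset\}. $$
On the rest of $R$, the degree equals $\deg(U,y)$. The shadow lies in the cone with vertex $y$ over the image of $\partial U\cap f^{-1}(R)$ under $(f-y)/|f-y|$. Hence
\begin{equation}\label{shadow}
|Z(U,R,y)|\leq C\ell^n\int_{\partial U\cap f^{-1}(R)}|f-y|^{1-n}\,d\HH^{n-1}.
\end{equation}
Since $\int_R|z-y|^{1-n}\,dy\leq C\ell$ for all $z\in R$, averaging gives
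\begin{equation}\label{goodshadow}
|Z(U,R,y)|\leq C\ell P(U,R)\quad\text{for some } y\in R\setminus f(\partial U).
\end{equation}

If $\deg(U,\cdot)$ takes one value on more than three quarters of $R$, we call that value $\deg(U,R)$. The notation $\deg(U,R)\neq0$ includes the assertion that it is defined. By \eqref{goodshadow}, there is $c_0$ such that
\begin{equation}\label{dominant}
\begin{gathered}
\text{if } P(U,R)\leq c_0\ell^{n-1}, \text{ then } \deg(U,R') \text{ is defined and is the same}\\
\text{for all boxes } R'\subseteq R \text{ with } |R'|\geq(\ell/2)^n.
\end{gathered}
\end{equation}

A set of nonzero degree can be cut down to one of controlled diameter, at the cost of little new boundary.

\begin{lemma}\label{sheet}
There are constants $c_1\leq c_0$ and $C_1$ as follows. Let $R$ be a box of size $\ell$, let $\lambda>0$ and $0<\eta\leq c_1$, and let $W\subseteq\Omega$ be open with
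$$ \deg(W,R)\neq0,\qquad P(W,R)\leq c_1\ell^{n-1},\qquad V(W,R)\leq\lambda\ell^n. $$
Then there is an open set $S\subseteq W$ with $\deg(S,R)\neq0$,
$$ \diam S\leq C_1\lambda\ell/\eta,\quad\text{and}\quad\HH^{n-1}(\partial S\cap W\cap f^{-1}(R))\leq\eta\ell^{n-1}. $$
\end{lemma}
\begin{proof}
Let $\kappa_y$ equal $|f-y|^{1-n}$ on $f^{-1}(R)$ and $0$ elsewhere. By averaging and Chebyshev's inequality, there is $y\in R$ such that $\deg(W,y)\neq0$, the fiber $f^{-1}(y)$ is finite, and
$$ \int_W\kappa_y\,d\HH^n\leq C\lambda\ell,\qquad\int_{\partial W}\kappa_y\,d\HH^{n-1}\leq Cc_1. $$
Let $\omega$ be the restriction of $\kappa_y\HH^{n-1}$ to $W$. By \eqref{eilenberg}, each point of $X$ is the center of a ball $B$ of radius at most $C_1\lambda\ell/(2\eta)$ with $\omega(\partial B)\leq C\eta/C_1$ and $\partial B\cap f^{-1}(y)=\emptyset$. Apply Lemma~\ref{uncross} to a finite cover by such balls. The sets $W\cap B_i'$ cover $\overline W\cap f^{-1}(y)$, so by Lemma~\ref{degree}(ii) one of them, $S=W\cap B_i'$, has $\deg(S,y)\neq0$.

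The diameter bound is clear, and $\partial S\subseteq\partial W\cup(W\cap\partial B_i')$. Since $\kappa_y\geq c\ell^{1-n}$ on $f^{-1}(R)$, the bound on the new boundary holds when $C_1$ is large. Finally, \eqref{shadow} gives $|Z(S,R,y)|\leq C(c_1+\eta)\ell^n$. This is less than $|R|/4$ when $c_1$ is small, and then $\deg(S,R)=\deg(S,y)\neq0$.
\end{proof}

The next proposition underlies both theorems. It is in the spirit of the slicing proof of rectifiability in \cite{AK}, in that we follow the fiber of $f$ as the base point varies. We track a set of nonzero degree through smaller and smaller dyadic cubes. When there are two disjoint sets to choose from, we keep the lighter one and start again.

\begin{prop}\label{mainprop}
Let $Q_0$ be a cube, let $U\subseteq\Omega$ be open with $\deg(U,Q_0)\neq0$, and let $L>0$. Then there are a measurable set $E\subseteq Q_0$ and an $L$-Lipschitz map $\sigma\colon E\to\overline U$ such that $f\circ\sigma=\mathrm{id}_E$ and
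$$ |Q_0\setminus E|\leq C\ell(Q_0)P(U,Q_0)+CL^{-1/2}\sqrt{V(U,Q_0)|Q_0|}. $$
\end{prop}
\begin{proof}
Fix $L$, and put $c_2=2^{-n-2}c_1$ and $C_2=2\cdot3^n/c_2$. Call $K>0$ \textit{admissible} if, for every pair $(U,Q_0)$ as in the statement, there are such $E$ and $\sigma$ with
$$ |Q_0\setminus E|\leq C_2\ell(Q_0)P(U,Q_0)+K\sqrt{V(U,Q_0)|Q_0|}. $$
Since $V(U,Q_0)\geq|f(U)\cap Q_0|\geq\frac34|Q_0|$, the choice $E=\emptyset$ shows that $2$ is admissible. We will show that if $K$ is admissible, then so is $\frac9{10}K+CL^{-1/2}$. The proposition follows after finitely many iterations.

Fix $(U,Q_0)$, and write $V=V(U,Q_0)$ and $P=P(U,Q_0)$. With large constants $C_3$ and $C_4\geq C_1$, set
$$ m=\frac V{|Q_0|},\qquad\eta=\sqrt{\frac mL},\qquad\lambda=C_3m,\qquad\Lambda=\frac{C_4\lambda}\eta,\qquad\tau=\frac{20\Lambda}L. $$
Thus $\tau=20C_3C_4\eta$ and $\eta|Q_0|=L^{-1/2}\sqrt{V|Q_0|}$. We may assume that $\eta\leq c_2$, $\tau\leq1$ and $P\leq c_2\ell(Q_0)^{n-1}$, since otherwise $E=\emptyset$ works. For open $S\subseteq U$, put
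$$ P'(S,R)=\HH^{n-1}(\partial S\cap U\cap f^{-1}(R)), $$
so that $P(S,R)\leq P(U,R)+P'(S,R)$.

\smallskip
\textit{Step 1: a stopping time.} For a dyadic subcube $Q$ of $Q_0$, let $Q^*=3Q\cap Q_0$, a box of size $\ell(Q)$. We will declare certain cubes \textit{active}. Each active cube $Q$ comes with an open set $S_Q\subseteq U$, and
\begin{equation}\label{active}
\begin{aligned}
P(U,Q^*)&\leq c_2\ell(Q)^{n-1}, &\qquad P'(S_Q,Q^*)&\leq2\eta\ell(Q)^{n-1},\\
\deg(S_Q,Q^*)&\neq0, & \diam S_Q&\leq\Lambda\ell(Q).
\end{aligned}
\end{equation}
The cube $Q_0$ is active, with $S_{Q_0}$ given by Lemma~\ref{sheet}.

Let $Q$ be a child of an active cube $\hat Q$, and let $\ell=\ell(Q)$. A \textit{candidate} for $Q$ is an open set $T\subseteq U$, all of whose points are within distance $4\Lambda\ell$ of $S_{\hat Q}$, such that
$$ P'(T,Q)\leq2^{n+1}\eta\ell^{n-1}\quad\text{and}\quad\deg(T,Q)\neq0. $$
By \eqref{active} and \eqref{dominant}, $S_{\hat Q}$ is a candidate. Apply the first of the following rules that fits.
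\begin{enumerate}[(a)]
\item If $P(U,Q^*)>c_2\ell^{n-1}$, then $Q$ is \textit{discarded}.
\item If $V(U,Q^*)>\lambda\ell^n$, then $Q$ is \textit{terminal}, and we set $U_Q=S_{\hat Q}$.
\item If $Q$ has two disjoint candidates, then $Q$ is \textit{terminal}, and we let $U_Q$ be a candidate with $V(U_Q,Q)\leq\frac12V(U,Q)$.
\item Otherwise, $Q$ is active.
\end{enumerate}

In case (d) we must construct $S_Q$. Pick $x\in S_{\hat Q}$. If $C_4$ is large, then \eqref{eilenberg} and the failure of (b) give $t\in(3\Lambda\ell,4\Lambda\ell)$ such that $W=U\cap B(x,t)$ satisfies $P'(W,Q^*)\leq\eta\ell^{n-1}$. Note that $S_{\hat Q}\subseteq W$. The set $T=W\setminus\overline{S_{\hat Q}}$ has $P'(T,Q)\leq(2^n+1)\eta\ell^{n-1}$, so $\deg(T,Q)$ is defined by \eqref{dominant}. It is zero, since otherwise $T$ and $S_{\hat Q}$ would be disjoint candidates. Lemma~\ref{degree}(ii), applied at almost every point of $Q$, and \eqref{dominant} now give
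$$ \deg(W,Q^*)=\deg(W,Q)=\deg(S_{\hat Q},Q)\neq0. $$
Lemma~\ref{sheet}, applied to $W$ and $Q^*$, yields $S_Q\subseteq W$ satisfying \eqref{active}. This set is itself a candidate for $Q$, and therefore it meets $S_{\hat Q}$.

\smallskip
\textit{Step 2: neighboring cubes.} Call two dyadic cubes \textit{neighbors} if they have the same side length and their closures meet. We claim that
\begin{equation}\label{neighbors}
S_Q\cap S_{Q'}\neq\emptyset\quad\text{whenever $Q$ and $Q'$ are active neighbors.}
\end{equation}
This is clear if $Q=Q'$. Otherwise, let $\ell$ be the side length and assume the claim for the parents $\hat Q,\hat Q'$. Then $S_{Q'}$ meets $S_{\hat Q'}$, which meets $S_{\hat Q}$, so every point of $S_{Q'}$ is within $3\Lambda\ell$ of $S_{\hat Q}$. Since $Q\subseteq(Q')^*$, it follows from \eqref{active} and \eqref{dominant} that $S_{Q'}$ is a candidate for $Q$. As (c) fails for $Q$, it meets $S_Q$.

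\smallskip
\textit{Step 3: the map $\sigma$.} We leave the boundaries of all dyadic cubes out of $E$. The set $E$ consists of two kinds of points.

First, it contains every $y$ that lies in infinitely many active cubes. The corresponding sets $S_Q$ converge to a point of $\overline U$, which we call $\sigma(y)$. Each $S_Q$ meets $f^{-1}(Q)$, so $f(\sigma(y))=y$.

Second, for each terminal cube $Q$, apply the admissibility of $K$ to $(U_Q,Q)$ to obtain $E_Q$ and $\sigma_Q$. Put into $E$ the points $y\in E_Q$ with $\dist(y,\partial Q)\geq\tau\ell(Q)$, and set $\sigma(y)=\sigma_Q(y)$.

In both cases, summing the distance bounds in the definition of a candidate gives
\begin{equation}\label{near}
\dist(\sigma(y),S_Q)\leq4\Lambda\ell(Q)\quad\text{for every active cube } Q\ni y.
\end{equation}
Let $y,z\in E$ be distinct. If they lie in the same terminal cube, then $d(\sigma(y),\sigma(z))\leq L|y-z|$ by construction. If not, choose active neighbors $Q\ni y$ and $Q'\ni z$ with the least possible side length $\ell$. Their children containing $y$ and $z$ either fail to be neighbors, or include a terminal cube. In either case $|y-z|\geq\tau\ell/2$. By \eqref{active}, \eqref{neighbors} and \eqref{near},
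$$ d(\sigma(y),\sigma(z))\leq10\Lambda\ell\leq L|y-z|. $$

\smallskip
\textit{Step 4: the measure of $Q_0\setminus E$.} A discarded cube satisfies $|Q|\leq c_2^{-1}\ell(Q)P(U,Q^*)$, and the boxes $Q^*$ of one generation overlap at most $3^n$ times. Summing over generations, the discarded cubes have total measure at most $\frac12C_2\ell(Q_0)P$. The margins removed from terminal cubes have total measure at most $2n\tau|Q_0|$.

It remains to sum $|Q\setminus E_Q|$ over the terminal cubes. These are disjoint and have side length at most $\ell(Q_0)/2$, so
$$ \sum_Q\ell(Q)P(U_Q,Q)\leq\tfrac12\ell(Q_0)P+2^{n+1}\eta|Q_0|. $$
On cubes of type (b), the maximal function of the measure $V(U,\,\cdot\cap Q_0)$ exceeds $c\lambda$. Their total measure is thus at most $CV/\lambda$, which is at most $|Q_0|/100$ when $C_3$ is large. Applying the Cauchy--Schwarz inequality to types (b) and (c) separately, we get
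$$ \sum_Q\sqrt{V(U_Q,Q)|Q|}\leq\Big(\frac1{10}+\frac1{\sqrt2}\Big)\sqrt{V|Q_0|}\leq\frac9{10}\sqrt{V|Q_0|}. $$
Altogether,
$$ |Q_0\setminus E|\leq C_2\ell(Q_0)P+\tfrac9{10}K\sqrt{V|Q_0|}+C\eta|Q_0|, $$
so $\frac9{10}K+CL^{-1/2}$ is admissible.
\end{proof}

Since $X$ is compact, the map $\sigma$ extends to $\overline E$ as an $L$-Lipschitz right inverse of $f$. We may therefore take $E$ to be a compact subset of $\overline{Q_0}$.

\begin{proof}[Proof of Theorem~\ref{sectionthm}]
Let $Q_0=(0,1)^n$ and $\Omega=f^{-1}(Q_0)$. Then $f(\partial\Omega)\subseteq\partial Q_0$, so $P(\Omega,Q_0)=0$ and $\deg(\Omega,\cdot)$ is constant on $Q_0$. If it were zero, Lemma~\ref{degree}(iii) would extend $f|_{\partial\Omega}$ to a map $\overline\Omega\to\partial Q_0$, and $f$ would not be essential. Now apply Proposition~\ref{mainprop} with $U=\Omega$ and $L=C\epsilon^{-2}\HH^n(X)$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

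Let $X$, $M$ and $\epsilon$ be as in Theorem~\ref{mainthm}. Rescale so that $w=1$, embed $X$ isometrically in $\ell_\infty$, and put $r=1/100$. We will show that if the theorem fails, then a small perturbation carries $X$ onto a set of small Hausdorff content. The content $\HH^n_\infty(Y)$ is the infimum of $\sum s_k^n$ over countable covers of $Y$ by balls of radii $s_k$. Whether the centers are required to lie in $Y$ affects only constants.

We need the following two results.

\begin{thm}[{Liokumovich--Lishak--Nabutovsky--Rotman \cite[Theorems 1.5 and 1.1]{LLNR}}]\label{llnr}
Let $Y$ be a compact metric space.
\begin{enumerate}[(i)]
\item $\UW_{n-1}(Y)\leq C\HH^n_\infty(Y)^{1/n}$.
\item Let $n\geq2$ and $\delta>0$. Every continuous map $g$ from a closed set $Y_0\subseteq Y$ to a Banach space has a continuous extension to $Y$ with
$$ \HH^n_\infty(g(Y))\leq C\HH^{n-1}_\infty(g(Y_0))^{n/(n-1)}+\delta. $$
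\end{enumerate}
\end{thm}

The hypotheses do not bound the number of $r$-balls needed to cover $X$. Our first step is to collapse the thin part of $X$, which is responsible for this. The idea of cutting off thin parts comes from \cite{Gromov, Wenger, LLNR}; Lemma~\ref{uncross} lets us do it in a single step.

\begin{lemma}\label{thin}
For each $0<\gamma<1$ there are an open set $A\subseteq X$, a nonempty finite set $X_0\subseteq X$, and a continuous map $g\colon X\to\ell_\infty$ such that
\begin{enumerate}[(i)]
\item $\#X_0\leq C(M/\gamma)^n$ and $\dist(x,X_0)\leq3r$ for all $x\in\overline A$,
\item $\HH^{n-1}(\partial A)\leq CM$,
\item $g$ is the identity on $\overline A$ and moves no point by more than $2r$, and
\item $\HH^n_\infty(g(X\setminus A))<\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cover $X$ by finitely many balls $B(z_k,\rho_k)$ with $z_k\in X$, $0<\rho_k\leq r$ and $\sum\rho_k^n\leq CM$. The measure $\mu=\HH^n+\sum\rho_k^n\delta_{z_k}$ on $X$ has mass at most $CM$. Let $\theta=c(\gamma/M)^{n-1}$, where $c\leq4^{-n}$ is small, and let
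$$ T=\{x\in X:\mu(B(x,r))\geq\theta r^n\}. $$
Let $X_0$ be a maximal $2r$-separated subset of $T$, or any single point if $T$ is empty. Then $\#X_0\leq CM/\theta\leq C(M/\gamma)^n$. By \eqref{eilenberg}, there is $t\in(2r,3r)$ such that $B_0=\{x\in X:\dist(x,X_0)<t\}$ has $\HH^{n-1}(\partial B_0)\leq CM$. Note that $T\subseteq B_0$.

For $x\in X\setminus B_0$, let $s(x)$ be the largest $s\in\{r,r/4,r/16,\dots\}$ with $\mu(B(x,s))\geq\theta s^n$. Such an $s$ exists, because if $x\in B(z_k,\rho_k)$ then the inequality holds for $\rho_k\leq s<4\rho_k$. Since $x\notin T$, we have $s(x)\leq r/4$ and $\mu(B(x,4s(x)))<\theta(4s(x))^n$.

By compactness and the Vitali covering lemma, there are finitely many disjoint balls $B(p_i,s_i)$, $i\geq1$, with $s_i=s(p_i)$, whose triples cover $X\setminus B_0$. Disjointness gives $\sum\theta s_i^n\leq CM$. Use \eqref{eilenberg} to choose balls $B_i$ with centers $p_i$, radii in $(3s_i,4s_i)$, and $\HH^{n-1}(\partial B_i)\leq C\theta s_i^{n-1}$. Apply Lemma~\ref{uncross} to the cover $B_0,B_1,\dots$ with $\omega=\HH^{n-1}$, and put $A=B_0'$. Then (i) and (ii) hold.

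Let $g$ be the identity outside $\bigcup_{i\geq1}B_i'$. If $n\geq2$, use Theorem~\ref{llnr}(ii) to extend $g$ from $\partial B_i'$ to $\overline{B_i'}$ with
$$ \HH^n_\infty(g(B_i'))\leq C(\theta s_i^{n-1})^{n/(n-1)}=C\theta^{1/(n-1)}\cdot\theta s_i^n. $$
Composing with the $1$-Lipschitz retraction of $\ell_\infty$ onto $\overline B(p_i,r)$, we may assume that the extension takes values in this ball. The contents add up to at most $C\theta^{1/(n-1)}M$, which is less than $\gamma$ when $c$ is small. If $n=1$ and $c$ is small, then $\partial B_i'$ is empty, and we send $B_i'$ to $p_i$. The rest of $X\setminus A$ lies in the $\HH^n$-null set $\bigcup_{i\geq0}\partial B_i$. This proves (iii) and (iv).
\end{proof}

The next lemma will be used to collapse $A$. It is here that Proposition~\ref{mainprop} enters.

\begin{lemma}\label{collapse}
Let $L\geq1$, and suppose that no compact set $E\subseteq[0,1]^n$ with $|E|\geq1-\epsilon$ admits a map $\sigma\colon E\to X$ satisfying \eqref{bilip}. Let $U\subseteq X$ be open, let $a\geq1/L$, and let $f\colon\overline U\to[0,a]^n$ be $1$-Lipschitz.

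Then for each $\delta>0$ there is a continuous map $f'\colon\overline U\to[0,a]^n$, equal to $f$ on $\partial U$, with
$$ |f'(\overline U)|\leq\frac{C\,P(U,(0,a)^n)}{\epsilon L}+\frac{C\,\HH^n(U)}{\epsilon^2L}+\delta. $$
\end{lemma}
\begin{proof}
We may assume that the right side is finite. Divide $(0,a)^n$ into congruent cubes of side $\ell\in[1/L,2/L]$. With $c$ small, call such a cube $Q$ \textit{light} if
$$ P(U,Q)\leq c\epsilon\ell^{n-1}\quad\text{and}\quad V(U,Q)\leq c\epsilon^2\ell^{n-1}. $$
The total measure of the other cubes is bounded by the first two terms in the desired estimate.

Let $Q$ be light. We apply Section~\ref{sec2} in the space $\overline U$, with $\Omega=U\cap f^{-1}(Q)$. Since $P(\Omega,Q)\leq P(U,Q)$, the degree $\deg(\Omega,Q)$ is defined. If it were nonzero, Proposition~\ref{mainprop} would give a compact set $E\subseteq\overline Q$ with $|E|\geq(1-\epsilon)|Q|$ and an $\ell^{-1}$-Lipschitz right inverse $\sigma$ of $f$ on $E$. Then $|y-z|\leq d(\sigma(y),\sigma(z))\leq\ell^{-1}|y-z|$, and rescaling $\overline Q$ to the unit cube contradicts our assumption. Thus $\deg(\Omega,Q)=0$.

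By \eqref{goodshadow}, there is $y\in Q\setminus f(\partial\Omega)$ whose shadow $Z=Z(\Omega,Q,y)$ has $|Z|\leq C\ell P(U,Q)<|Q|/2$. It follows that $\deg(\Omega,y)=0$. On $\partial\Omega$, write $f=y+\rho\,(q-y)$ with continuous maps $q\colon\partial\Omega\to\partial Q$ and $\rho\colon\partial\Omega\to[0,1]$. Extend $q$ and $\rho$ to $\overline\Omega$, with the same targets, by Lemma~\ref{degree}(iii) and Tietze's theorem. On $\overline\Omega$, set
$$ f_k=y+\min\{1,\rho+k\dist(\cdot,\partial\Omega)\}\,(q-y), $$
where the minimum is $1$ if $\partial\Omega$ is empty. Then $f_k=f$ on $\partial\Omega$, and $f_k$ sends points at distance at least $1/k$ from $\partial\Omega$ into $\partial Q$. For $x\in\partial\Omega$, the segment $[f(x),q(x)]$ lies in the compact set $Z\cup\partial Q$. By uniform continuity, $f_k(\overline\Omega)$ lies in any given neighborhood of this set once $k$ is large. Hence
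$$ \limsup_{k\to\infty}|f_k(\overline\Omega)|\leq|Z|\leq C\ell P(U,Q). $$

Let $f'=f_k$ on $U\cap f^{-1}(Q)$ for each light cube $Q$, with $k$ large, and let $f'=f$ elsewhere. Since $f(\partial U)$ is null, summing over the cubes gives the estimate.
\end{proof}

To apply Lemma~\ref{collapse}, we map $A$ into an $n$-dimensional cubical complex; compare the rectangular nerves of \cite{Guth}. This map must not expand the collapsed thin part too much, and so we can afford losses only logarithmic in $\#X_0$. We achieve this with the exponentially shifted distance functions of Miller, Peng and Xu \cite{MPX}. The estimate we need is essentially \cite[Lemma 2.2]{MPVX}.

\begin{lemma}\label{shifts}
Let $N\geq n+2$, let $a_1,\dots,a_N\in\RR$, and let $\xi_1,\dots,\xi_N$ be independent exponential random variables of mean $1/\beta$. Let $h$ be the difference between the largest and the $(n+2)$-nd largest of the numbers $\xi_i-a_i$. Then $\mathbb P(h\leq t)\leq(\beta t)^{n+1}$ for all $t>0$.
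\end{lemma}
\begin{proof}
Condition on the set $I$ of indices of the $n+1$ largest numbers, and on all $\xi_j$ with $j\notin I$. This determines the $(n+2)$-nd largest number $v$. The $\xi_i$ with $i\in I$ are then independent exponential variables conditioned on $\xi_i-a_i>v$. Their densities are at most $\beta$, so each event $\xi_i-a_i\leq v+t$ has probability at most $\beta t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Put $\gamma=c_*/M$ and $L=C_*\epsilon^{-2}M(\log M)^{n+2}$. The constants $c_*\leq1$ and $C_*\geq3$ will be chosen in this order, depending only on $n$, and the constants $C$ below are independent of them. Suppose that the conclusion fails for this $L$.

Take $A$, $X_0$ and $g$ from Lemma~\ref{thin}. Cover $g(X\setminus A)$ by balls $B(z_k,s_k)$ in $\ell_\infty$ with $\sum s_k^n<\gamma$. List $X_0$ as $x_1,\dots,x_N$, with each point repeated $n+2$ times, and put $\beta=r^{-1}\log(10N)$. Then
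\begin{equation}\label{beta}
1\leq\beta\leq C\log(M/c_*).
\end{equation}
In particular, $\gamma\beta^n\to0$ as $c_*\to0$, uniformly in $M$.

\smallskip
\textit{Step 1: choosing the shifts.} With $\xi_i$ as in Lemma~\ref{shifts}, define $u_i(z)=\xi_i-\|z-x_i\|$ for $z\in\ell_\infty$. Let $v(z)$ be the $(n+2)$-nd largest of these numbers, and let $h=\max_iu_i-v$. The function $h$ is $2$-Lipschitz. By Lemma~\ref{shifts}, it vanishes somewhere in a given ball of radius $s$ with probability at most $(2\beta s)^{n+1}$. As $\HH^{n+1}(X)=0$, almost surely $h>0$ on $X$.

Put $H=h^{-n}\min\{1,(Lh)^{-1}\}$. Summing the bound of Lemma~\ref{shifts} over dyadic ranges of $h$ gives, at each point,
$$ \mathbb E\,h^{-n}\leq C\beta^n\quad\text{and}\quad\mathbb E\,H\leq C\beta^{n+1}L^{-1}\log L. $$
(The logarithm counts the dyadic ranges between $1/L$ and $1$.) Also $\mathbb P(\max_i\xi_i>r)\leq Ne^{-\beta r}=1/10$. By Markov's inequality, we can fix $\xi_1,\dots,\xi_N\in[0,r]$ so that $h>0$ on $X$ and
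\begin{gather}
\sum_ks_k^n\,h(z_k)^{-n}\leq C\gamma\beta^n,\label{good1}\\
\int_Xh^{-n}\,d\HH^n+\int_{\partial A}h^{-n}\,d\HH^{n-1}\leq CM\beta^n,\label{good2}\\
\int_XH\,d\HH^n\leq CM\beta^{n+1}L^{-1}\log L.\label{good3}
\end{gather}
If $c_*$ is small, then \eqref{good1} gives $h(z_k)>2s_k$, so $h>0$ on each $B(z_k,s_k)$.

\smallskip
\textit{Step 2: a map to a cubical complex.} Define $\pi\colon\{h>0\}\to[0,1]^N$ by
$$ \pi_i=\max\{u_i-v,0\}/h. $$
At each point, at most $n+1$ coordinates are nonzero and one of them equals $1$. So $\pi$ takes values in the $n$-skeleton of $[0,1]^N$. The numerators and the denominator are $2$-Lipschitz, and hence, with $C_5=4\sqrt{2n+2}$,
\begin{equation}\label{pilip}
|\pi(z)-\pi(z')|\leq C_5\|z-z'\|/h(z).
\end{equation}

To return to $\ell_\infty$, set $b(p)=\sum p_ix_i/\sum p_i$ for $p\in[0,1]^N$ with $\sum p_i\geq1$. We have $\|b(p)-b(p')\|\leq C|p-p'|$ whenever $p$ and $p'$ each have at most $n+1$ nonzero coordinates and all the corresponding $x_i$ lie in a set of diameter at most $3$.

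If $h(z)>0$ and $\dist(z,X_0)\leq4r$, then $v(z)\geq-4r$ because of the repetitions in our list. Consequently $\|z-x_i\|\leq5r$ whenever $\pi_i(z)>0$. Writing $F(z)$ for the smallest closed face of $[0,1]^N$ containing $\pi(z)$, we conclude for such $z$ that
\begin{equation}\label{face}
b \text{ is $C$-Lipschitz on } F(z), \text{ and } \|b(p)-z\|\leq5r \text{ for all } p\in F(z).
\end{equation}

Let $\chi\colon\ell_\infty\to[0,1]$ be $r^{-1}$-Lipschitz, equal to $1$ where $\dist(\cdot,X_0)\leq3r$ and to $0$ where $\dist(\cdot,X_0)\geq4r$. On $\{h>0\}$, define
$$ \Psi(z)=z+\chi(z)\big(b(\pi(z))-z\big). $$
This map is continuous and moves points by at most $5r$. For $z,z'\in B(z_k,s_k)$,
$$ \|\Psi(z)-\Psi(z')\|\leq Cs_k\big(1+h(z_k)^{-1}\big). $$
Indeed, if $\chi$ is positive at both points, this follows from \eqref{pilip} and the bounds on $b$, as $s_k<1$. If $\chi(z')=0$, say, it follows from $\chi(z)\leq\|z-z'\|/r$. Therefore, by \eqref{good1},
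\begin{equation}\label{thinsmall}
\HH^n_\infty\big(\Psi(g(X\setminus A))\big)\leq C\gamma\beta^n.
\end{equation}

\smallskip
\textit{Step 3: collapsing $A$.} For $j\geq0$, let $I_j=(2^jC_5/L,\,2^{j+1}C_5/L)$. Use \eqref{eilenberg} to choose $t_j\in I_j$ so that $Y_j=X\cap\{h=t_j\}$ satisfies $\HH^{n-1}(Y_j)\leq Ct_j^{-1}\HH^n(X\cap h^{-1}(I_j))$. Then
\begin{equation}\label{levels}
\frac1L\sum_jt_j^{-n}\HH^{n-1}(Y_j)\leq C\int_XH\,d\HH^n.
\end{equation}
For each relatively open $n$-dimensional face $F$ of $[0,1]^N$ and each $j\geq0$, let
$$ U_{F,j}=\{x\in A:\pi(x)\in F,\ t_j<h(x)<t_{j+1}\}. $$
These sets are disjoint, and they are open in $X$ because $F$ is open in the $n$-skeleton. Only finitely many are nonempty. A point of $\partial U_{F,j}\cap\pi^{-1}(F)$ lies in $Y_j$, in $Y_{j+1}$, or in $\partial A\cap\{t_j<h<t_{j+1}\}$.

Identify $\overline F$ with $[0,1]^n$ and put $a=t_j/C_5\geq1/L$. By \eqref{pilip}, the map $f=a\pi$ is $1$-Lipschitz on $\overline{U_{F,j}}$. Apply Lemma~\ref{collapse} to it, and replace $\pi$ by $f'/a$ on $U_{F,j}$. Doing this for all $F$ and $j$ produces a continuous map $\pi'$ on $\overline A$, equal to $\pi$ outside the sets $U_{F,j}$, with $\pi'(x)\in F(x)$ for all $x$. Since $t_{j+1}\leq4t_j$ and the sets $\pi^{-1}(F)$ are disjoint, taking the errors $\delta$ small gives
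\begin{align*}
\sum_{F,j}\HH^n(\pi'(U_{F,j}))\leq{}&\frac C{\epsilon L}\Big(\int_{\partial A}h^{-n}\,d\HH^{n-1}+\sum_jt_j^{-n}\HH^{n-1}(Y_j)\Big)\\
&+\frac C{\epsilon^2L}\int_Xh^{-n}\,d\HH^n+\gamma.
\end{align*}

Every remaining point of $\overline A$ lies in the $\HH^n$-null set $\partial A\cup\bigcup_jY_j$, is sent by $\pi$ to the $(n-1)$-skeleton, or satisfies $h<t_0$. Only the last kind contributes to the measure of the image, and by \eqref{pilip} the contribution is at most
$$ C\int_{X\cap\{h<t_0\}}h^{-n}\,d\HH^n\leq C\int_XH\,d\HH^n. $$
Combining these bounds with \eqref{good2}, \eqref{good3} and \eqref{levels}, we obtain
\begin{equation}\label{thicksmall}
\HH^n(\pi'(\overline A))\leq\gamma+\frac{CM\beta^n}L\Big(\frac1{\epsilon^2}+\frac{\beta\log L}\epsilon\Big).
\end{equation}

\smallskip
\textit{Step 4: the contradiction.} Define $\Phi\colon X\to\ell_\infty$ to be $b\circ\pi'$ on $\overline A$ and $\Psi\circ g$ on $X\setminus A$. Both formulas equal $b\circ\pi$ on $\partial A$, so $\Phi$ is continuous. It moves points by at most $7r$. Precomposing a map on $\Phi(X)$ with $\Phi$ thus increases the diameters of fibers by at most $14r$, and so $\UW_{n-1}(\Phi(X))\geq1-14r>1/2$. Theorem~\ref{llnr}(i), together with \eqref{face}, \eqref{thinsmall} and \eqref{thicksmall}, gives
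$$ c\leq\HH^n_\infty(\Phi(X))\leq C\gamma\beta^n+\frac{CM\beta^n}L\Big(\frac1{\epsilon^2}+\frac{\beta\log L}\epsilon\Big). $$

Fix $c_*$ small enough for Step 1 and so that the first term on the right is less than $c/2$. Constants may now depend on $c_*$, and \eqref{beta} becomes $\beta\leq C\log M$. Also $\epsilon\log L\leq C(\log C_*)(\log M)$. The second term is therefore at most $C(\log C_*)/C_*$, which is less than $c/2$ when $C_*$ is large. This contradiction proves the theorem with $C_n=C_*$.
\end{proof}

\end{document}
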